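\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
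\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Sobolev well-posedness of the three-dimensional\\ hydrostatic Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional hydrostatic Navier-Stokes equations, that is, the primitive equations with vertical viscosity only. Convexity of the velocity profile allows one to go below analytic regularity in two dimensions, but in three dimensions no profile is convex in every horizontal direction. We give a substitute for convexity, and prove that it yields local well-posedness in Sobolev spaces for an open set of large data, when the flow is driven by non-parallel stresses at the top and the bottom. Near the steady shear flow the solutions are global, at every Reynolds number. We also show that between two no-slip walls a generic three-dimensional profile has unstable modes with growth rate proportional to the frequency.
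\end{abstract}

\section{Introduction}

We consider, in the layer $\Omega=\T^2\times(0,1)$, the system
\begin{subequations}\label{HNS}
\begin{align}
\pa_tu+u\cdot\nabla u+w\,\pa_zu+\nabla p-\pa_z^2u-\eps\Delta u&=0,\\
\pa_zp=0,\qquad \dv u+\pa_zw&=0,\\
\pa_zu|_{z=i}=\tau_i,\qquad w|_{z=i}&=0,\qquad i=0,1.\label{BC}
\end{align}
\end{subequations}
The unknowns are the horizontal velocity $u\in\R^2$, the vertical velocity $w$ and the pressure $p$. The operators $\nabla$, $\dv$, $\Delta$ act on the horizontal variable $x\in\T^2$, and the vertical viscosity has been scaled to one. Our subject is the case $\eps=0$. We keep a horizontal viscosity $\eps\in[0,1]$ because all our estimates are uniform in it.

The constant vectors $\tau_1,\tau_0\in\R^2$ are a wind stress at the surface and a prescribed drag at the bottom. Their difference $B=\tau_1-\tau_0$ is balanced by the mean pressure gradient, so that $p-B\cdot x$ is periodic. The system then has the steady solution
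\[
U(z)=\tau_0z+\tfrac12Bz^2,\qquad w=0 .
\]

For $\eps>0$, \eqref{HNS} is the dynamical core of the primitive equations of the ocean \cite{LTW}. These are globally well-posed \cite{CT}, even without vertical viscosity \cite{CLT}. In a thin layer, however, the horizontal viscosity is the smaller of the two, and the estimates of these papers degenerate as $\eps\to0$. The reason is that
\begin{equation}\label{psi}
w=-\psi[u],\qquad \psi[u]:=\int_0^z\dv u\,dz',
\end{equation}
so that the term $w\,\pa_zu$ loses a horizontal derivative. For general data this loss is real. Renardy \cite{Re} observed that if, for a shear flow $f(z)$, the equation
\begin{equation}\label{disp}
\int_0^1\frac{dz}{(f(z)-c)^2}=0
\end{equation}
has a non-real root, then perturbations of frequency $k$ grow like $e^{\sigma kt}$. Nonlinear consequences in the inviscid case are drawn in \cite{HKN,ILT}. Accordingly, the existence theory for general data is set in analytic spaces \cite{KTVZ,PZZ,LLT}.

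In two dimensions this instability is ruled out by convexity of the profile. Under that assumption the inviscid equations are well-posed in Sobolev spaces \cite{Br,Gr,MW}, through an energy estimate on the vorticity with the weight $1/\pa_z^2u$, the \emph{hydrostatic trick}. G\'erard-Varet, Masmoudi and Vicol \cite{GMV} carried this idea over to the viscous system with no-slip walls, and obtained well-posedness in the Gevrey class $9/8$. The exponent was raised to $3/2$ in \cite{GIM} for the linearized system, and in \cite{WW}. The authors of \cite{GMV} motivate the problem by the stability of the primitive equations at small $\eps$, and they ask whether Sobolev regularity can be reached.

All these results are two-dimensional. To our knowledge, in three dimensions no class of data without symmetry is known for which the system with $\eps=0$ is well-posed below analyticity. (The Gevrey result of \cite{LY} concerns a hyperbolic modification.) The Prandtl equations even suggest that there is none, since they are linearly ill-posed in Sobolev spaces as soon as the shear $\pa_zu$ turns with height \cite{LWY}.

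Two obstacles appear in three dimensions. First, a wave with horizontal direction $e$ sees the profile $e\cdot u$. Since $e\cdot\pa_z^2u$ is linear in $e$, it vanishes for some direction, and there the hydrostatic trick is not available. Second, the velocity has a component transverse to the wave, on which the trick says nothing. The vertical motion forces this component with the loss of one derivative (the lift-up effect), and it feeds back on the rest of the flow when the background depends on $x$.

We show that both obstacles can be overcome. For \eqref{HNS}, the turning of the shear is in fact what makes the problem well-posed.

\section{Main results and strategy}

Write $|h|_{m,j}$ for the norm of $H^m(\T^2;H^j(0,1))$. For a horizontal vector field $v$ and an integer $s\ge0$, set
\[
\norm{v}_{E^s}^2=|v|_{s+\frac78,0}^2+|\dv\pa_zv|_{s,0}^2,\qquad
\norm{v}_{\cV^s}=\norm{v}_{E^s}+|v|_{s-10,5}\quad(s\ge20).
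\]
Let $\cV^s$ be the space of fields with finite norm that satisfy the linear compatibility conditions
\begin{equation}\label{compat}
\dv\int_0^1v\,dz=0,\qquad
\pa_zv=0\ \text{ and }\ \pa_z^3v=\tau_i\cdot\nabla v-\tau_i\dv v\ \text{ at }z=i .
\end{equation}
It contains all fields of $H^{s+2}(\Omega)$ satisfying \eqref{compat}.

Our substitute for convexity involves an absolute constant $c_*>0$, which is fixed in Section~\ref{sec:mono}. We say that $u$ satisfies \emph{condition} (R) if, for every unit vector $e\in\R^2$,
\begin{equation}\label{R}
\text{either}\quad \inf_\Omega|e\cdot\pa_z^2u|>0,\qquad
\text{or}\quad \sup_{x\in\T^2}\norm{e\cdot\pa_z^2u(x,\cdot)}_{H^1(0,1)}<c_*\,|e\cdot\tau_0| .
\end{equation}
Thus in each direction the profile is strictly convex, strictly concave, or close to a linear one.

\begin{theorem}[\bf Local well-posedness in Sobolev spaces]\label{thm:local}
Let $s\ge20$, and let $u_*\in U+\cV^s$ satisfy {\rm(R)}. There exist $T,C>0$ and a neighborhood of $u_*$ in $U+\cV^s$ with the following property. For every $u_0$ in this neighborhood and every $\eps\in[0,1]$, system \eqref{HNS} has a unique solution with datum $u_0$ such that $u-U\in L^\infty(0,T;\cV^s)$. This solution satisfies {\rm(R)} on $[0,T]$, and $\norm{u(t)-U}_{\cV^s}\le C$. Two such solutions $u,u'$, with viscosities $\eps,\eps'$, obey
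\begin{equation}\label{stab}
\sup_{[0,T]}\norm{u-u'}_{E^0}\le C\big(\norm{u_0-u_0'}_{E^0}+|\eps-\eps'|\big).
\end{equation}
\end{theorem}

\begin{theorem}[\bf Global solutions]\label{thm:global}
Let $s\ge20$, and let $\tau_0,\tau_1$ be any two linearly independent vectors. There exist $\delta_0,c,C>0$ such that, if $v_0\in\cV^s$ has zero mean over $\Omega$ and $\norm{v_0}_{\cV^s}\le\delta_0$, then for every $\eps\in[0,1]$ the solution with datum $U+v_0$ is global, and
\[
\norm{u(t)-U}_{\cV^s}\le C\norm{v_0}_{\cV^s},\qquad
\norm{u(t)-U}_{E^s}\le Ce^{-ct}\norm{v_0}_{E^s},\qquad t\ge0 .
\]
\end{theorem}

One may ask why we do not use the no-slip conditions of \cite{GMV}. For a smooth solution with no-slip walls, each vertical profile $V=u(t,x,\cdot)$ satisfies
\begin{equation}\label{noslip}
V(0)=V(1)=0,\qquad V''(0)=V''(1),
\end{equation}
because both second derivatives equal $\nabla p$. The next statement shows that no open condition on such profiles can exclude Renardy's instability in three dimensions.

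\begin{proposition}[\bf Generic instability between no-slip walls]\label{prop:noslip}
Among the profiles $V\in C^\infty([0,1];\R^2)$ satisfying \eqref{noslip}, an open and dense set has the following property. There are $\sigma>0$ and infinitely many $\xi\in\Z^2$ for which the linearized system
\[
\pa_ty+V\cdot\nabla y-\psi[y]V'+\nabla\pi-\pa_z^2y=0,\qquad \pa_z\pi=0,\qquad y|_{z=0,1}=0,\quad\psi[y]|_{z=1}=0
\]
has a nonzero solution $y=e^{\lambda t+i\xi\cdot x}\hat y(z)$ with $\re\lambda\ge\sigma|\xi|$.
\end{proposition}

\noindent Let us comment on these results.
\begin{itemize}
\item Condition (R) is open. The flow $U$ satisfies it exactly when $\tau_0$ and $\tau_1$ are linearly independent: the first alternative holds when $e\cdot B\ne0$, and the second when $e\cdot B=0$.
\item Condition (R) does not restrict the size of the horizontal derivatives. Let $\bar v(x)$ be any smooth divergence-free field, and let $\phi$ be a cutoff equal to $1$ near $0$. For $\tau_0,\tau_1$ independent and $l$ small,
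\[
u_*=U+\bar v+\sum_{i=0,1}\tfrac16(z-i)^3\phi\Big(\frac{z-i}{l}\Big)\,\tau_i\cdot\nabla\bar v
\]
belongs to $U+\cV^s$ and satisfies (R), since the sum is $O(l^{1/2})$ in $H^3(0,1)$.
\item By \eqref{stab} and interpolation, the solution depends continuously on the datum in $E^{s-1}$. Moreover the primitive equations converge to the system with $\eps=0$ at the rate $O(\eps)$ in $E^0$, for data of finite smoothness.
\item The numbers $20$ and $7/8$ are not optimal. Our proof uses the vertical viscosity, and does not apply to the inviscid equations. We leave out rotation and buoyancy.
\end{itemize}

\noindent{\bf Strategy of the proof.} We describe a perturbation $y$ by the quantities $P=\dv\pa_zy$ and $Z=\curl y$, as in the theory of Orr-Sommerfeld and Squire. Around a shear flow, and at the frequency $\xi=ke$, they solve
\[
(\pa_t+ikf-\pa_z^2)P=ikf''\psi,\qquad (\pa_t+ikf-\pa_z^2)Z=ikg'\psi,\qquad \pa_z^2\psi=P,
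\]
where $f$ and $\pm g$ are the components of the flow along $e$ and $e^\perp$. When the background depends on $x$, a term of the form $\pa_zZ$ is added to the first equation. To close the estimates, we must therefore control $Z$ in $L^2_{t,x,z}$ with no loss in $k$.

In the directions where $f$ is almost linear, the flow mixes. A positive commutator gives a bound on $k^{1/2}\psi$ in $L^2_tH^1_z$, and a dual bound on $Z$. Together they absorb both right-hand sides. The commutator uses the weight $\arctan D_z$. Such ``ghost weights'' go back to \cite{Al}, and were used for shear flows in \cite{Zi,BGM}.

In the directions where $f$ is convex there is in general no such gain, and $P$ is estimated by a version of the hydrostatic trick. The lift-up term is cancelled in the combination $Z-(g'/f'')P$, in the spirit of the good unknowns of \cite{AWXY,MW2}. But $P$ satisfies a Dirichlet condition and $Z$ a Neumann condition, so the cancellation has to be cut off near the walls. This costs a factor $k^{7/60}$. On the other hand, the fields $\pa_z$ and $\pa_t+u\cdot\nabla$ satisfy H\"ormander's bracket condition \cite{Ho}, and an argument of Kohn's type \cite{Ko} gains a factor $k^{1/6}$. The gain exceeds the cost, and the estimate closes in Sobolev spaces.

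\section{Preliminaries}\label{sec:prelim}

\subsection{Norms and notation}

We denote by $\norm{\cdot}$ and $\ip\cdot\cdot$ the norm and scalar product of $L^2(\Omega)$, and by $\norm{\cdot}_{L^2_t}$ the norm of $L^2((0,T)\times\Omega)$. Subscripts $t,z$ stand for derivatives. We set $D=-i\nabla$, $D_z=-i\pa_z$, $\nabla^\perp=(-\pa_2,\pa_1)$, and
\[
\norm{h}_{-1}=\sup\big\{|\ip h\phi|:\ \phi|_{z=0,1}=0,\ \norm{\phi_z}\le1\big\}.
\]
Any $F$ can be written $F=\pa_zF_1$ with $\norm{F_1}=\norm F_{-1}$. For small $l$, $\chi_l(z)\in[0,1]$ is a smooth cutoff which vanishes within distance $l$ of the walls, equals $1$ at distance at least $2l$, and satisfies $|\chi_l'|\le C/l$. Translating the two boundary strips by $2l$, we see that
\begin{equation}\label{strip}
\norm h^2\le C\norm{\chi_lh}^2+Cl^2\norm{h_z}^2 .
\end{equation}

In Sections \ref{sec:prelim} to \ref{sec:lin} we fix a background $u$ on $[0,T]$, with $u_z|_{z=i}=\tau_i$ and $\psi[u]|_{z=1}=0$. It need not solve any equation. We set
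\begin{equation}\label{M}
M=\max_{|\alpha|\le3,\ j\le3}\norm{\pa_x^\alpha\pa_z^j(u-U)}_{L^\infty}+\max_{j\le2}\norm{\pa_t\pa_z^ju}_{L^\infty},
\end{equation}
the norms being taken over $[0,T]\times\Omega$. We assume that $M\le M_0$ and that, for some $\delta>0$, each unit vector $e$ is of one of the following two types on the whole of $[0,T]$:
\begin{align}
&\text{\emph{convex}:}&&|e\cdot u_{zz}|\ge\delta;\label{typeC}\\
&\text{\emph{monotone}:}&&\sup_{t,x}\norm{e\cdot u_{zz}}_{H^1(0,1)}\le c_*|e\cdot\tau_0|\quad\text{and}\quad|e\cdot\tau_0|\ge\delta.\label{typeM}
\end{align}
If $u_*$ satisfies (R), then by compactness of the circle there is $\delta>0$ such that this assumption holds whenever
\begin{equation}\label{close}
\sup_{t,x}\norm{\pa_z^2(u-u_*)}_{H^1(0,1)}\le\delta .
\end{equation}
In these sections, the constants in $\les$ and $O(\cdot)$ depend on $\tau_0,\tau_1,\delta,M_0$, but never on $T$, $\eps$ or the frequency. We write
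\[
X=\pa_t+u\cdot\nabla,\qquad L=X-\pa_z^2-\eps\Delta .
\]

\subsection{Divergence and vorticity}

The linearization of \eqref{HNS} at $u$, with a source $\Phi$, is
\begin{equation}\label{lin}
\begin{gathered}
Ly-\psi[u]\,y_z+y\cdot\nabla u-\psi\,u_z+\nabla\pi=\Phi,\qquad \psi=\psi[y],\\
\pi_z=0,\qquad y_z|_{z=0,1}=0,\qquad\psi|_{z=1}=0,
\end{gathered}
\end{equation}
with $\pi$ periodic. Let $P=\dv y_z=\psi_{zz}$ and $Z=\curl y=\pa_1y_2-\pa_2y_1$. The divergence of \eqref{lin} reads $L\psi_z-u_z\cdot\nabla\psi+\Delta\pi=H$, where
\[
H=\dv\Phi+\psi[u]P+\nabla\psi[u]\cdot y_z+\psi\dv u_z-y\cdot\nabla\dv u-2\,\mathrm{tr}(\nabla u\nabla y).
\]
When we apply $\pa_z$, the pressure disappears and the two terms $u_z\cdot\nabla\psi_z$ cancel. Taking also the curl of \eqref{lin}, we obtain
\begin{subequations}\label{PZ}
\begin{align}
LP&=u_{zz}\cdot\nabla\psi+\pa_zH,& P|_{z=0,1}&=\psi|_{z=0,1}=0,\\
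LZ&=u_z\cdot\nabla^\perp\psi+H',& Z_z|_{z=0,1}&=0 .
\end{align}
\end{subequations}
Here $H'$ is the sum of $\curl\Phi$, of $\psi[u]Z_z$, and of products of $y,\nabla y,y_z,\psi$ with horizontal derivatives of $u$, $u_z$ or $\psi[u]$. Hence
\begin{equation}\label{H}
\norm H+|H'|_{-\frac14,0}\les|\Phi|_{1,0}+M\ell(y),\qquad
\ell(y):=\norm P+|y|_{1,0}+|y_z|_{\frac34,0}.
\end{equation}

\subsection{Frequency blocks}

We fix an aperture $\vartheta\in(0,1)$, small in terms of $\tau_0,\tau_1,\delta,M_0$. For a unit vector $e$, let
\[
\cC_e=\{\tfrac12<e\cdot\xi<2,\ |e^\perp\cdot\xi|<\vartheta\},\qquad
\cC_e'=\{\tfrac14<e\cdot\xi<4,\ |e^\perp\cdot\xi|<2\vartheta\}.
\]
Choose finitely many real functions $\varphi_j\in C_c^\infty(\cC_{e_j})$ such that $\sum_j\sum_{k\in2^\Z}\varphi_j(\xi/k)^2=1$ for $\xi\ne0$. The operators $\Pi=\varphi_j(D/k)$ with $k\ge1$ are called blocks. For $m\in C_c^\infty(\R^2)$ and functions $a,h$ of $x$, we use the standard estimates
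\begin{align}
k\norm{[m(D/k),a]h}_{L^2}+\norm{[m(D/k),a]\nabla h}_{L^2}&\le C_m\norm{\nabla a}_{L^\infty}\norm h_{L^2},\label{comm}\\
\sum_\Pi\norm{[\Pi,a]\nabla h}_{L^2}^2&\les\norm{\nabla a}^2_{W^{2,\infty}}\norm h_{L^2}^2 .\label{commsum}
\end{align}
Both follow by Taylor expansion of $a$ in the kernel of the commutator. For a function $h$ with horizontal spectrum in $k\cC'_e$, we set
\[
[h]^2=\sup_{[0,T]}\norm h^2+\int_0^T\big(\norm h^2+\norm{h_z}^2+\eps k^2\norm h^2\big)\,dt .
\]
The following estimate is the heart of the paper. It is proved in the next two sections.

\begin{proposition}\label{prop:block}
There is $k_0$ such that the following holds for $k\ge k_0$ and every unit vector $e$. Let $P=\psi_{zz}$ and $Z$ have spectrum in $k\cC_e$, satisfy the boundary conditions of \eqref{PZ}, and solve
\[
LP=u_{zz}\cdot\nabla\psi+F,\qquad LZ=u_z\cdot\nabla^\perp\psi+G .
\]
Define
\[
\cS_P^2=\norm{P(0)}^2+\int_0^T\big(\norm F_{-1}^2+M^2\norm P^2\big)dt,\qquad
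\cS^2=\cS_P^2+k^{-\frac14}\norm{Z(0)}^2+k^{-\frac12}\norm G_{L^2_t}^2 .
\]
Then
\begin{equation}\label{block}
[P]^2+k^{-\frac14}[Z]^2\les\cS^2,\qquad
\norm Z_{L^2_t}^2\les\norm P_{L^2_t}^2+k^{-\frac1{12}}\cS^2 .
\end{equation}
\end{proposition}

\section{Estimates in the monotone directions}\label{sec:mono}

Here $e$ satisfies \eqref{typeM}, and we put $\kappa=k|e\cdot\tau_0|\ge\delta k$. For $\vartheta$ small, $\tau_0\cdot\xi$ has a fixed sign on $k\cC_e$, and
\begin{equation}\label{narrow}
|\tau_0\cdot\xi|\ge\tfrac14\kappa\ \text{ on }k\cC_e,\qquad
k\sup_{t,x}\big(\norm{e\cdot u_{zz}}_{H^1(0,1)}+\vartheta\norm{u_{zz}}_{H^1(0,1)}\big)\le2c_*\kappa .
\end{equation}
In this section the constants denoted by $C$ or $C_0$ are absolute.

\begin{lemma}\label{lem:mono}
Let $c_*$ be small enough and $k$ large. Let $h$ have spectrum in $k\cC_e$ and solve
\[
Lh=\pa_zR_1+R_0+S,\qquad S|_{z=0,1}=0 .
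\]
Assume either that $h|_{z=0,1}=0$, or that $h_z|_{z=0,1}=0$ and $R_1=0$. Then
\[
\sup_{[0,T]}\norm h^2+\int_0^T\big(\norm{h_z}^2+\kappa^{\frac23}\norm h^2+\kappa\norm h_{-1}^2+\eps\norm{\nabla h}^2\big)dt
\le C_0\Big(\norm{h(0)}^2+\int_0^T\cR^2dt\Big),
\]
where $\cR^2=\norm{R_1}^2+\kappa^{-\frac23}\norm{R_0}^2+\kappa^{-1}\norm{S_z}^2$.
\end{lemma}

\begin{proof}
Let $\lambda=\kappa^{1/3}$ and $\chi=\chi_{1/\lambda}$, and let $g=\chi h$, extended by zero to $z\in\R$. We write $H^{-1}$ for $L^2(\T^2;H^{-1}(\R))$, and take $k$ so large that $M\lambda^{-2}\le c_*$. Define
\[
m(\eta)=\arctan\eta+\arctan\frac\eta\lambda,\qquad
\cQ=\kappa\ip{m'(D_z)g}{g},\qquad \cN^2=\cQ+\norm{h_z}^2,
\]
and $\norm h_\lambda^2=\norm{h_z}^2+\lambda^2\norm h^2$.

\medskip\noindent{\bf What $\cN$ controls.} We have $\kappa m'=\kappa(1+\eta^2)^{-1}+\lambda^4(\lambda^2+\eta^2)^{-1}$. The first term gives $\kappa\norm g_{H^{-1}}^2\le\cQ$. The second gives, by the Cauchy-Schwarz inequality,
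\[
\lambda^2\norm g^2\le\cQ^{1/2}\norm g_\lambda\le C\cQ^{1/2}\norm h_\lambda .
\]
With \eqref{strip}, it follows that $\norm h_\lambda\le C\cN$. Next, if $\phi$ vanishes at the walls, then $\norm{(1-\chi)\phi}\le C\lambda^{-1}\norm{\phi_z}$, so that $\norm h_{-1}\le C\norm g_{H^{-1}}+C\lambda^{-1}\norm h$. Altogether,
\begin{equation}\label{Ncontrols}
\norm h_\lambda^2+\kappa\norm g^2_{H^{-1}}+\kappa\norm h_{-1}^2\le C\cN^2 .
\end{equation}

\noindent{\bf The energy inequality.} We test the equation with $h$. Since $|\ip Sh|\le\norm{S_z}\norm h_{-1}$ and $|\dv u|\le2M$, \eqref{Ncontrols} yields
\begin{equation}\label{monoenergy}
\frac12\frac d{dt}\norm h^2+\norm{h_z}^2+\eps\norm{\nabla h}^2\le Cc_*\cN^2+C\cR\cN .
\end{equation}

\noindent{\bf The commutator.} The operator $K=\chi\,m(D_z)\chi$ is self-adjoint. It satisfies $\norm{Kh}\le C\norm h$ and $\norm{Kh}_\lambda\le C\norm h_\lambda$, and $Kh$ vanishes near the walls. We have
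\begin{equation}\label{virial}
\frac d{dt}\ip{Kh}h=\ip{[u,m(D_z)]\cdot\nabla g}g+\ip{(\dv u)Kh}h+2\re\ip{Xh}{Kh}.
\end{equation}
Substitute $Xh=h_{zz}+\eps\Delta h+\pa_zR_1+R_0+S$. By Hardy's inequality, $|\ip S{Kh}|\le C\norm{S_z}\norm g_{H^{-1}}$. So the last two terms of \eqref{virial} are bounded by
\[
C\big(c_*\cN^2+\norm{h_z}\cN+\eps\norm{\nabla h}^2+\cR\cN\big).
\]
For the first term, write $u=u|_{z=0}+\tau_0z+b$, where $b_{zz}=u_{zz}$ and $b=b_z=0$ at $z=0$. We extend $b$ to $H^3(\R)$ by a bounded linear operator; this does not affect \eqref{virial}. The part $u|_{z=0}$ commutes with $m(D_z)$. Since $[z,m(D_z)]=im'(D_z)$, the part $\tau_0z$ contributes
\[
-\ip{m'(D_z)(\tau_0\cdot D)g}g .
\]
By \eqref{narrow}, this has a fixed sign and modulus at least $\cQ/4$.

It remains to bound the contribution of $b$. With $\langle\eta\rangle^2=1+\eta^2$, we have
\[
|\arctan\eta-\arctan\eta'|\le\frac{C\langle\eta-\eta'\rangle^2}{\langle\eta\rangle\langle\eta'\rangle},\qquad
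\Big|\arctan\frac\eta\lambda-\arctan\frac{\eta'}\lambda\Big|\le\frac{|\eta-\eta'|}\lambda .
\]
If $\eta\eta'\ge0$, the first inequality follows from $\sin(\arctan\eta-\arctan\eta')=(\eta-\eta')/(\langle\eta\rangle\langle\eta'\rangle)$. Otherwise $\langle\eta\rangle\langle\eta'\rangle\le\langle\eta-\eta'\rangle^2$. Moreover $\norm{\langle\eta\rangle^2\hat b}_{L^1}\le C\norm b_{H^3}$. We split $b\cdot\nabla$ along $e$ and $e^\perp$, and use Young's inequality in $\eta$ together with \eqref{narrow}:
\[
|\ip{[b,m(D_z)]\cdot\nabla g}g|\le Cc_*\kappa\big(\norm g_{H^{-1}}^2+\lambda^{-1}\norm g^2\big)\le Cc_*\cN^2 .
\]

Integrating \eqref{virial} in time, we arrive at
\[
\int_0^T\cQ\,dt\le C\sup_{[0,T]}\norm h^2+C\int_0^T\big(c_*\cN^2+\norm{h_z}\cN+\eps\norm{\nabla h}^2+\cR\cN\big)dt .
\]
We bound $C\norm{h_z}\cN$ by $\frac12\cN^2+C'\norm{h_z}^2$, and add a large multiple of the time integral of \eqref{monoenergy}. This gives
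\[
\sup_{[0,T]}\norm h^2+\int_0^T\big(\cN^2+\eps\norm{\nabla h}^2\big)dt\le C\norm{h(0)}^2+C\int_0^T\big(c_*\cN^2+\cR\cN\big)dt .
\]
For $c_*$ small, the lemma follows from \eqref{Ncontrols}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block} for monotone $e$]
Apply the lemma to $P$, with $\pa_zR_1=F$ and $S=u_{zz}\cdot\nabla\psi$. Since $\norm{\psi_z}=\norm P_{-1}$, \eqref{narrow} gives $\kappa^{-1}\norm{S_z}^2\le Cc_*^2\kappa\norm P_{-1}^2$. We now fix $c_*$ so small that this term is absorbed. Then
\[
[P]^2+k\norm{\psi_z}_{L^2_t}^2\les\cS_P^2 .
\]
Next apply the lemma to $Z$, with $R_0=G$ and $S=u_z\cdot\nabla^\perp\psi$. Here $\kappa^{-1}\norm{S_z}^2\les k\norm{\psi_z}^2$, so that
\[
[Z]^2+k^{\frac23}\norm Z_{L^2_t}^2\les\norm{Z(0)}^2+k^{-\frac23}\norm G^2_{L^2_t}+\cS_P^2\les k^{\frac14}\cS^2 .
\]
This implies \eqref{block}.
\end{proof}

\section{Estimates in the convex directions}\label{sec:convex}

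Here $e$ satisfies \eqref{typeC}. We assume $e\cdot u_{zz}\ge\delta$; in the other case one changes the sign of the energy \eqref{symm} below. Let $r\in C_c^\infty(\R^2)$ be real, with $|r|\le16\vartheta$ and $r(\xi)=(e^\perp\cdot\xi)/(e\cdot\xi)$ on $\cC'_e$. On functions with spectrum in $k\cC'_e$ we have, with $\pa_e=e\cdot\nabla$,
\[
u_{zz}\cdot\nabla=\cA\,\pa_e,\qquad \cA=e\cdot u_{zz}+(e^\perp\cdot u_{zz})\,r(D/k).
\]
In the same way $u_z\cdot\nabla^\perp=\cB\,\pa_e$, where $\cB$ has the same form with coefficients taken from $u_z$.

For each $(t,z)$, the operators $\cA$ and $\cB$ are bounded on $L^2(\T^2)$. For $\vartheta$ small, $\re\ip{\cA h}h\ge\frac\delta2\norm h^2$. Hence $\Sigma=\cA^{-1}$ is bounded, and $\re\ip{\Sigma h}h\gtrsim\norm h^2$. By \eqref{M} and \eqref{comm}, in operator norm,
\begin{equation}\label{opbounds}
[X,\Sigma],\ [\pa_z,\Sigma],\ [\nabla,\Sigma]=O(M),\qquad \cA-\cA^*=O(M/k).
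\end{equation}
The commutators of $\cB$ with $X$, $\pa_z$ and $\nabla$ are $O(1)$.

\subsection{The hydrostatic trick}

\begin{lemma}\label{lem:P}
In the setting of Proposition~\ref{prop:block}, $[P]\les\cS_P$.
\end{lemma}

\begin{proof}
By \eqref{opbounds},
\begin{equation}\label{symm}
\frac d{dt}\re\ip{\Sigma P}P=\re\ip{(\Sigma+\Sigma^*)(P_{zz}+\eps\Delta P+\cA\pa_e\psi+F)}P+O(M)\norm P^2 .
\end{equation}
Now $(\Sigma+\Sigma^*)\cA=2+\Sigma^*(\cA-\cA^*)$, and
\[
\re\ip{\pa_e\psi}P=-\re\ip{\pa_e\psi_z}{\psi_z}=0 .
\]
So the term $\cA\pa_e\psi$ contributes only $O(M)\norm P^2$. We integrate by parts in the other terms. There is no boundary contribution, because $P$ vanishes at the walls. Using also $\norm P\le\norm{P_z}$, we find for some $c>0$
\[
\frac d{dt}\re\ip{\Sigma P}P+c\norm{P_z}^2+c\,\eps\norm{\nabla P}^2\les\big(M\norm P+\norm F_{-1}\big)\norm{P_z}+\eps M\norm P\norm{\nabla P}.
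\]
Young's inequality concludes the proof.
\end{proof}

\subsection{A hypoelliptic estimate}

\begin{lemma}\label{lem:hypo}
Let $k$ be large and $d=k^{-1/3}$. Let $h$ have spectrum in $k\cC_e'$, and assume that
\[
(X-\eps\Delta)h=\pa_zR_1+R_0\qquad\text{for } d<z<1-d .
\]
Then
\[
k^{\frac13}\norm h_{L^2_t}^2\les A^2:=[h]^2+\norm{R_1}_{L^2_t}^2+k^{-\frac23}\norm{R_0}_{L^2_t}^2 .
\]
\end{lemma}

\begin{proof}
Let $I=(2d,1-3d)$, and write $\norm\cdot_I$ for the norm of $L^2((0,T)\times\T^2\times I)$. Let $Y=u_z\cdot\nabla$ and $Y'=u_{zz}\cdot\nabla$. We shall often use that $kd^2=d^{-1}$.

\medskip\noindent{\bf The first bracket.} We claim that
\begin{equation}\label{bracket1}
\norm{Yh}_I\les k^{\frac23}A .
\end{equation}
Let $\rho$ be an even mollifier of mass one supported in $(-d,d)$, and let $h^d=\rho*_zh$. The commutator of this mollification with $u\cdot\nabla$, applied to $h$, equals
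\[
\int\rho(\zeta)\big(u(z+\zeta)-u(z)\big)\cdot\nabla h(z+\zeta)\,d\zeta
=\int\zeta\rho(\zeta)\,u_z(z)\cdot\nabla\big(h(z+\zeta)-h(z)\big)d\zeta+O(kd^2\norm h),
\]
since $\int\zeta\rho=0$. Its norm is thus $O(kd^2)(\norm h+\norm{h_z})$. For $z\in I$ put $h_1=h^d(z)$, $h_2=h^d(z+d)$, $u_1=u(z)$ and $u_2=u(z+d)$. Then
\[
(\pa_t+u_j\cdot\nabla-\eps\Delta)h_j=S_j,\qquad\norm{S_j}_I\les d^{-1}A,\qquad j=1,2 .
\]
Let $W=(u_2-u_1)\cdot\nabla$. With scalar products taken over $\T^2\times I$,
\begin{align*}
\frac d{dt}\ip{Wh_1}{h_2}={}&-\ip{Wh_1}{Wh_2}+\ip{[\pa_t+u_1\cdot\nabla,W]h_1}{h_2}+\ip{(\dv u_1)Wh_1}{h_2}\\
&+\ip{W(S_1+\eps\Delta h_1)}{h_2}+\ip{Wh_1}{S_2+\eps\Delta h_2}.
\end{align*}
Both $W$ and $[\pa_t+u_1\cdot\nabla,W]$ are vector fields with coefficients of size $O(d)$. After integration in time, the left-hand side, the second and third terms on the right, and the terms containing $\eps$ are therefore all $O(kd)A^2=O(d^{-2})A^2$. Further,
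\[
\norm{W(h_2-h_1)}_I\les kd^2\norm{h_z}_{L^2_t}\le d^{-1}A,\qquad
\ip{WS_1}{h_2}=-\ip{S_1}{Wh_2}-\ip{\dv(u_2-u_1)S_1}{h_2}.
\]
We obtain $\norm{Wh_1}_I^2\les d^{-1}A\norm{Wh_1}_I+d^{-2}A^2$, and so $\norm{Wh_1}_I\les d^{-1}A$. Finally $\norm{Wh_1-d\,Yh}_I\les kd^2A=d^{-1}A$. This proves \eqref{bracket1}.

\medskip\noindent{\bf The second bracket.} Let $l=k^{-1/6}$ and $\chi=\chi_l$, which is supported in $I$. As $Y'=[\pa_z,Y]$,
\[
\ip{\chi Y'h}{Y'h}=-\ip{\pa_z(\chi Y'h)}{Yh}-\ip{\chi Y'h}{Yh_z}.
\]
The operator $Y^*Y'-(Y')^*Y$ is of first order in $x$. Hence
\[
\ip{\chi Y'h}{Yh_z}=\ip{\chi Yh}{Y'h_z}+O(k)\norm h\norm{h_z}.
\]
On the other hand, $Y'=\cA\pa_e$ gives $\ip{\chi Y'h}{Y'h}\gtrsim k^2\norm{\chi h}^2$. We integrate in time and use \eqref{bracket1}:
\[
k^2\norm{\chi h}_{L^2_t}^2\les k\big(l^{-1}\norm h_{L^2_t}+A\big)k^{\frac23}A .
\]
By \eqref{strip}, $\norm h_{L^2_t}^2\les k^{-\frac16}A\norm h_{L^2_t}+k^{-\frac13}A^2$. The lemma follows.
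\end{proof}

\subsection{The good unknown}

\begin{proof}[Proof of Proposition~\ref{prop:block} for convex $e$]
Let $\tilde\Pi=\tilde\varphi(D/k)$, where $\tilde\varphi\in C_c^\infty(\cC'_e)$ equals $1$ on $\cC_e$. Define
\[
\Gamma=\tilde\Pi\,\cB\,\Sigma,\qquad l=k^{-\frac25},\qquad\chi=\chi_l,\qquad h=Z-\chi\Gamma P .
\]
Then $h$ has spectrum in $k\cC'_e$, and $h_z=0$ at the walls. The operators $\Gamma$, $\Gamma_z=[\pa_z,\Gamma]$ and $[X,\Gamma]$ are bounded, and $\norm{[\Delta,\Gamma]P}\les k\norm P$. Write $F=\pa_zF_1$ with $\norm{F_1}=\norm F_{-1}$. We have
\[
L(\chi\Gamma P)=\chi\tilde\Pi\cB\pa_e\psi+\chi\Gamma\pa_zF_1+\chi[X-\eps\Delta,\Gamma]P-\pa_z\big((\chi\Gamma)_zP\big)-(\chi\Gamma)_zP_z .
\]
Away from the walls, the first term cancels the lift-up term $\cB\pa_e\psi$ up to a commutator. Precisely, $Lh=\pa_zR_1+R_0+G+R_b$, with
\begin{align*}
R_1&=(\chi\Gamma)_zP-\chi\Gamma F_1,\\
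R_0&=\chi\Gamma_z(P_z+F_1)-\chi[X-\eps\Delta,\Gamma]P-\chi[\tilde\Pi,\cB]\pa_e\psi,\\
R_b&=\chi'\,\Gamma(P_z+F_1)+(1-\chi)\cB\pa_e\psi .
\end{align*}
The function $R_1$ vanishes near the walls. Hardy's inequality gives $\norm{\chi'P}\les\norm{P_z}$, so by \eqref{comm} and Lemma~\ref{lem:P},
\[
\norm{R_1}_{L^2_t}+\norm{R_0}_{L^2_t}\les\cS_P .
\]
The term $R_b$ is supported within distance $2l$ of the walls. Since $\norm{\psi(z)}_{L^2_x}\les z(1-z)\norm P$,
\[
\norm{R_b}_{L^1_zL^2_x}\les l^{-\frac12}\big(\norm{P_z}+\norm{F_1}\big)+kl^2\norm P\les k^{\frac15}\big(\norm{P_z}+\norm{F_1}\big).
\]

Let $\cN^2=[h]^2+k^{1/3}\norm h_{L^2_t}^2$. The inequality $\norm h_{L^\infty_zL^2_x}^2\les\norm h(\norm h+\norm{h_z})$ shows that the norm of $h$ in $L^2_tL^\infty_zL^2_x$ is $O(k^{-1/12})\cN$. We test the equation with $h$, and note that $\frac15-\frac1{12}=\frac7{60}$:
\[
[h]^2\les\norm{h(0)}^2+k^{-\frac13}\cN^2+\big(k^{\frac7{60}}\cS_P+k^{-\frac16}\norm G_{L^2_t}\big)\cN .
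\]
For large $k$ we have $2l<k^{-1/3}$, so $R_b$ does not enter Lemma~\ref{lem:hypo}. We apply that lemma with $R_1+h_z$ and $R_0+G$ in place of $R_1$ and $R_0$, and get
\[
\cN^2\les[h]^2+\cS_P^2+k^{-\frac23}\norm G_{L^2_t}^2 .
\]
For $k$ large the last two inequalities imply, since $\frac7{60}<\frac18$,
\[
\cN\les\norm{Z(0)}+k^{\frac7{60}}\cS_P+k^{-\frac16}\norm G_{L^2_t}\les k^{\frac18}\cS .
\]
In particular $\norm h^2_{L^2_t}\les k^{\frac14-\frac13}\cS^2=k^{-\frac1{12}}\cS^2$. As $Z=h+\chi\Gamma P$ and $[\chi\Gamma P]\les[P]$, we obtain \eqref{block}.
\end{proof}

\section{Estimates for the linearized system}\label{sec:lin}

For a solution $y$ of \eqref{lin} on $[0,T]$, we define
\[
\cE(y)^2=\sup_{[0,T]}\norm y_{E^0}^2+\int_0^T\big(|y|_{1,0}^2+|y_z|_{\frac78,0}^2+\norm{P_z}^2\big)dt,\qquad
\cF^2=\int_0^T|\Phi|_{1,0}^2\,dt .
\]
The function $\ell(y)$ of \eqref{H} satisfies $\norm{\ell(y)}_{L^2(0,T)}\les\cE(y)$.

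\begin{proposition}\label{prop:lin}
Let $y$ be a solution of \eqref{lin} with $\cE(y)<\infty$.
\begin{enumerate}
\item[\rm(i)] For every $\gamma\in(0,1)$ there are $T_\gamma,C_\gamma>0$ such that, if $T\le T_\gamma$,
\begin{equation}\label{linest}
\cE(y)\les\norm{y(0)}_{E^0}+\cF
\end{equation}
and $\norm{\ell(y)}_{L^2(0,T)}\le C_\gamma\norm{y(0)}_{E^0}+\gamma\cF$.
\item[\rm(ii)] Let $\tau_0,\tau_1$ be linearly independent. There is $M_*>0$ such that \eqref{linest} holds for every $T$, provided $M\le M_*$ and $\int_\Omega y=0$ for all $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf High frequencies.} For a block $\Pi$, the pair $(\Pi P,\Pi Z)$ solves the system of Proposition~\ref{prop:block} with
\[
F=\pa_z\Pi H-[\Pi,u]\cdot\nabla P+[\Pi,u_{zz}]\cdot\nabla\psi,\qquad
G=\Pi H'-[\Pi,u]\cdot\nabla Z+[\Pi,u_z]\cdot\nabla^\perp\psi .
\]
By \eqref{H} and \eqref{commsum}, the sum of $\cS^2$ over the blocks is $O(\cT^2)$, where
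\[
\cT^2=\norm{y(0)}_{E^0}^2+\cF^2+M^2\int_0^T\ell(y)^2dt .
\]
For $K\ge k_0$, let $y^\sharp$ be the part of $y$ with frequencies $|\xi|>4K$, and let $y^\flat=y-y^\sharp$. Recall that $|\xi|^2|\hat y|^2=|\hat\psi_z|^2+|\hat Z|^2$ and $\norm{\psi_z}\le\norm P$. Summing \eqref{block} over the blocks with $k\ge K$, we find
\begin{equation}\label{high}
\cE(y^\sharp)\les\cT,\qquad
\int_0^T\ell(y^\sharp)^2dt\les\norm P_{L^2_t}^2+K^{-\frac1{12}}\cT^2,
\end{equation}
with constants independent of $K$.

\medskip\noindent{\bf Proof of (i).} Let $T\le1$ and $\cR^2=\norm{y(0)}_{E^0}^2+T^{1/2}(\cF^2+\cE(y)^2)$. We test \eqref{lin} with $y$. The pressure and the transport terms vanish, and $\norm\psi\le\norm P$. Thus
\[
\sup_{[0,T]}\norm y^2+\norm{y_z}_{L^2_t}^2\les\norm{y(0)}^2+\int_0^T\big(\norm\Phi+\norm y_{E^0}\big)\norm y\,dt\les\cR^2 .
\]
The low frequency part $P^\flat$ of $P$ solves a heat equation with Dirichlet conditions. Its source is bounded in $\norm\cdot_{-1}$ by $\norm H+C_K\norm P$, and $\norm P_{L^2_t}\le\cR$. Together with \eqref{high}, these two remarks give
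\begin{equation}\label{twoineq}
\cE(y)^2\le C\cT^2+C_K\cR^2,\qquad
\int_0^T\ell(y)^2dt\le CK^{-\frac1{12}}\cT^2+C_K\cR^2 .
\end{equation}
Fix $K$ so that $CM_0^2K^{-1/12}\le\frac12$. The second inequality then gives $\cT^2\les\cF^2+\cR^2$. For $T$ small, the first one yields $\cE(y)+\cT\les\norm{y(0)}_{E^0}+\cF$. To get the bound on $\ell(y)$, we go back to the second inequality of \eqref{twoineq}, and choose first $K$ large and then $T$ small in terms of $\gamma$.

\medskip\noindent{\bf Proof of (ii).} The flow $U$ satisfies (R). So we may take $M_0=1$, and a fixed $\delta$ for all small $M$. Let $K=k_0$. Each of the finitely many Fourier modes with $0<|\xi|\le4K$ solves
\begin{align*}
(\pa_t+i\xi\cdot U-\pa_z^2+\eps|\xi|^2)\hat P&=i(\xi\cdot B)\hat\psi+\hat F,\\
(\pa_t+i\xi\cdot U-\pa_z^2+\eps|\xi|^2)\hat Z&=i(\xi^\perp\cdot U')\hat\psi+\hat G,
\end{align*}
where $\norm{\hat F}_{-1}+\norm{\hat G}\les|\Phi|_{1,0}+M\ell(y)$. Since $\int_0^1\hat\psi\overline{\hat P}\,dz$ is real, the energy estimate for the first equation bounds $\hat P$ in $L^\infty_tL^2_z\cap L^2_tH^1_z$, uniformly in $T$.

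The operator $-\pa_z^2+i\xi\cdot U$ with Neumann conditions is accretive and sectorial, and has compact resolvent. An eigenvalue on the imaginary axis would have a constant eigenfunction. This would force $\xi\cdot U$ to be constant, which is impossible as $\tau_0,\tau_1$ are independent. Its semigroup thus decays exponentially. This bounds $\hat Z$ in $L^2_tL^2_z$, and then in $L^\infty_tL^2_z\cap L^2_tH^1_z$ by the energy estimate.

Finally, the mode $\xi=0$ of $y$ has zero mean in $z$, and solves the Neumann heat equation with a source of size $O(\norm\Phi+M\ell(y))$. Hence $\cE(y^\flat)\les\cT$. With \eqref{high}, we get $\cE(y)\les\norm{y(0)}_{E^0}+\cF+M\cE(y)$, and we conclude by taking $M_*$ small.
\end{proof}

\section{Estimates for the time and vertical derivatives}

From now on $u=U+v$ is a solution of \eqref{HNS}. Set
\[
Q(a,b)=a\cdot\nabla b-\psi[a]\,b_z=\dv(a\otimes b)-\pa_z(\psi[a]\,b).
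\]
The perturbation solves
\begin{equation}\label{veq}
v_t-v_{zz}-\eps\Delta v+\nabla\tilde p=-N,\qquad N=Q(U,v)+Q(v,U)+Q(v,v),
\end{equation}
with $\tilde p$ periodic, $v_z|_{z=0,1}=0$ and $\psi[v]|_{z=1}=0$. The last condition in \eqref{compat} says that $v_t$ satisfies the Neumann condition at $t=0$, whatever the value of $\eps$.

To bound $M$, we trade horizontal derivatives for vertical ones. Let
\[
\cY^m=L^\infty(0,T;H^m_xL^2_z)\cap L^2(0,T;H^m_xH^1_z).
\]

\begin{lemma}\label{lem:vert}
Let $v(0)\in\cV^s$ and $Y=\norm{v(0)}_{\cV^s}+\norm v_{\cY^s}<\infty$. There are $C$ and $n$, independent of $T$ and $\eps$, such that
\[
\sup_{[0,T]}\ \sum_{2i+j\le5}|\pa_t^iv|_{s-4i-2j,\,j}\le C(Y+Y^n).
\]
\end{lemma}

\begin{proof}
In this proof, ``$f\in E$'' means that the norm of $f$ in $E$ is bounded by an expression $C(Y+Y^n)$. By interpolation, $v(0)\in H^{s-2j}_xH^j_z$ for $j\le5$. The equation then shows that $\pa_t^iv(0)\in H^{s-4i-2j}_xH^j_z$ for $2i+j\le5$. For $m\ge3$ and fields $a,b$ with $\psi[a]|_{z=1}=0$, the two expressions of $Q$ give
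\begin{align}
|Q(a,b)|_{m-1,0}&\le C\big(|a|_{m,1}|b|_{m,0}+|a|_{m,0}|b|_{m,1}\big),\label{Q1}\\
\norm{Q(a,b)}_{H^{m-1}_x(H^1_z)^*}&\le C|a|_{m,0}|b|_{m,0}.\label{Q2}
\end{align}
The terms of $N$ containing $U$ are bounded in $H^{m-1}_xL^2_z$ by $C|v|_{m,0}$.

The field $\pa_t^iv$ solves \eqref{veq} with the source $-\pa_t^iN$ and the same boundary conditions. For $i\le2$, the differentiation in time is justified by linear parabolic theory and \eqref{compat}. Suppose that $i\le2$ and $v,\dots,\pa_t^iv\in\cY^m$, with $m=s-4i$; this holds for $i=0$. By \eqref{Q1}, $\pa_t^iN\in L^2_tH^{m-1}_xL^2_z$. We test the equation with $\pa_t^{i+1}v$ in $H^{m-2}_xL^2_z$. The pressure drops out, and we get
\[
\pa_t^iv\in L^\infty_tH^{m-2}_xH^1_z,\qquad \pa_t^{i+1}v\in L^2_tH^{m-2}_xL^2_z .
\]
If $i\le1$, \eqref{Q2} now gives $\pa_t^{i+1}N\in L^2_tH^{m-3}_x(H^1_z)^*$. Testing the equation for $\pa_t^{i+1}v$ with $\pa_t^{i+1}v$, we obtain $\pa_t^{i+1}v\in\cY^{m-4}$. This proves the lemma for $j\le1$.

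The cases $j\ge2$ follow by induction on $j$ from
\[
\pa_z^2\pa_t^iv=\pa_t^{i+1}v-\eps\Delta\pa_t^iv+\nabla\pa_t^i\tilde p+\pa_t^iN,
\]
where $-\nabla\tilde p$ is the gradient part of $\int_0^1N\,dz$.
\end{proof}

Since $s\ge20$, the lemma bounds $v$, $v_t$ and $v_{tt}$ in $H^{10}_xH^j_z$ with $j=5,3,1$ respectively. By interpolation and the Sobolev embedding,
\begin{equation}\label{holder}
\sup_{[0,T]}\norm v_{H^{10}_xH^4_z}+\sup_{[0,T]}\norm{v_t}_{H^{10}_xH^{11/4}_z}+
\sup_{|t-t'|\le1}\frac{|v(t)-v(t')|_{10,4}+|v_t(t)-v_t(t')|_{10,\frac{11}4}}{|t-t'|^{1/8}}\le C(Y+Y^n).
\end{equation}
The norms appearing here control the quantities in \eqref{M} and \eqref{close}.

\section{Proof of Theorems \ref{thm:local} and \ref{thm:global}}

\noindent{\bf Approximate solutions.} Assume first that $\eps>0$ and that $v_0=u_0-U$ is a trigonometric polynomial in $x$. For $m\ge2$, the map $v\mapsto N$ sends $H^{m+1}_xL^2_z\cap H^m_xH^1_z$ into $H^m_xL^2_z$, with tame bounds. The first of these spaces is the form domain of $-\pa_z^2-\eps\Delta$ on the second. So \eqref{veq} is a semilinear parabolic problem, which is solved by contraction. The solution is smooth in $x$, and can be continued as long as $|v|_{3,0}+|v|_{2,1}$ stays bounded. We now estimate it independently of $\eps$ and of the degree of $v_0$.

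\medskip\noindent{\bf Horizontal derivatives.} For $|\alpha|\le s$, the field $y=\pa_x^\alpha v$ solves \eqref{lin} with the source
\[
\Phi_0=Q(v,v),\qquad
\Phi_\alpha=-\sum_{0<\beta<\alpha}\binom\alpha\beta Q(\pa_x^\beta v,\pa_x^{\alpha-\beta}v)\quad(\alpha\ne0).
\]
The Gagliardo-Nirenberg inequalities in $x$, applied for each $z$, give
\begin{equation}\label{tame}
|\Phi_\alpha|_{1,0}\le CM\big(|v|_{s+1,0}+|v_z|_{s,0}\big)\le CM\sum_{|\beta|\le s}\ell(\pa_x^\beta v).
\end{equation}
We put $\cE_s=\sum_{|\alpha|\le s}\cE(\pa_x^\alpha v)$. This quantity controls $\sup\norm v_{E^s}$ and $\norm v_{\cY^s}$.

\medskip\noindent{\bf A uniform time of existence.} Let $\delta$ be associated with $u_*$ as in \eqref{close}. Choose a bounded neighborhood of $u_*$ in which the left-hand side of \eqref{close} is at most $\delta/2$. Choose $M_0$ so that, for all data in this neighborhood, the quantity \eqref{M} evaluated at $t=0$ is at most $M_0-1$. By \eqref{holder}, there is a maximal interval $[0,T')$, with $T'>0$, on which the solution exists and satisfies \eqref{close} and $M\le M_0$.

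On this interval we apply Proposition~\ref{prop:lin}(i) to each $\pa_x^\alpha v$, with $\gamma$ small in terms of $M_0$ and $s$. Up to the time $\min(T',T_\gamma)$, the second estimate there and \eqref{tame} give
\[
\sum_{|\alpha|\le s}\norm{\ell(\pa_x^\alpha v)}_{L^2(0,T)}\le C\norm{v_0}_{E^s}.
\]
Then \eqref{linest} gives $\cE_s\le C\norm{v_0}_{E^s}$. By Lemma~\ref{lem:vert}, $v$ is bounded in $\cV^s$, and \eqref{holder} holds with a uniform constant. Consequently there is $T\in(0,T_\gamma]$, independent of $\eps$ and of the datum, such that up to the time $\min(T',T)$ the left-hand side of \eqref{close} is at most $3\delta/4$ and $M\le M_0-\frac12$. This forces $T'>T$.

\medskip\noindent{\bf Stability and passage to the limit.} Let $u,u'$ be two solutions, with viscosities $\eps,\eps'$, that satisfy \eqref{close} and $M\le M_0$. Since the nonlinearity is quadratic, $y=u-u'$ solves \eqref{lin} with the background $\frac12(u+u')$ and the source $\Phi=(\eps-\eps')\Delta u'$. This background also satisfies \eqref{close} and $M\le M_0$. Hence \eqref{linest} gives \eqref{stab}.

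For a general datum and $\eps\in[0,1]$, we truncate the Fourier series of $v_0$ in $x$, which preserves \eqref{compat}, and we approximate $\eps$ by positive values. By \eqref{stab}, the corresponding solutions converge in $L^\infty(0,T;E^0)$. They are bounded in $L^\infty(0,T;\cV^s)$. The limit is therefore a solution of \eqref{HNS}, and it inherits all the bounds. It satisfies (R) if $\delta$ has been taken small enough.

\medskip\noindent{\bf Uniqueness.} Let $u'$ be any solution with $u'-U\in L^\infty(0,T;\cV^s)$. By the equation, $u'_t$ is bounded in $H^{s-12}_xH^3_z$. So $M$ is finite for $u'$, and $u'$ is continuous in time in the norm of \eqref{close}. If $u'(t_0)=u(t_0)$, then \eqref{close} holds for both solutions shortly after $t_0$, and \eqref{linest} shows that they coincide there. Thus $u'=u$ on $[0,T]$. Theorem~\ref{thm:local} is proved.

\medskip\noindent{\bf Global solutions.} We consider again the approximate solutions. The mean of $v$ is conserved, because $Q$ is in divergence form. As long as $M\le M_*$, Proposition~\ref{prop:lin}(ii) and \eqref{tame} give
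\[
\cE_s\le C\norm{v_0}_{E^s}+CM\cE_s,
\]
with $C$ independent of $T$. Reducing $M_*$, we obtain $\cE_s\le C\norm{v_0}_{E^s}$. For $\delta_0\le1$, Lemma~\ref{lem:vert} then gives $M+\sup\norm v_{\cV^s}\le C\norm{v_0}_{\cV^s}$. If $\delta_0$ is small, this is less than $M_*/2$, and the solution is global.

The same estimate, started at a time $t$, shows that
\[
\sup_{t'\ge t}\norm{v(t')}_{E^s}^2+J(t)\le C\norm{v(t)}_{E^s}^2,\qquad J(t):=\int_t^\infty\norm v_{E^s}^2\,dt' .
\]
Hence $J\le-CJ'$, so that $J$ decays exponentially, and $\norm{v(t+1)}_{E^s}^2\le CJ(t)$. These bounds pass to the limit as above. This proves Theorem~\ref{thm:global}.\qed

\appendix
\section{Proof of Proposition~\ref{prop:noslip}}

Call $V$ unstable if, for some unit vector $e$, equation \eqref{disp} with $f=e\cdot V$ has a root with $\im c>0$. By Hurwitz's theorem, this condition is open in $V$ and in $e$.

\medskip\noindent{\bf Unstable profiles are dense.} After a small perturbation preserving \eqref{noslip}, the vectors $V'(0)$ and $V'(1)$ are independent. Let $e_0$ be a unit vector orthogonal to their difference, and let $f_0=e_0\cdot V$. Then $f_0'(0)=f_0'(1)\ne0$ and $f_0''(0)=f_0''(1)$. In particular $f_0$ has a zero in $(0,1)$. By Sard's theorem, a further small perturbation supported in $(0,1)$ makes all the zeros of $f_0$ simple. Changing $f_0''$ slightly at an interior zero, we may also assume that
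\[
\varrho_*:=-\sum_{z\in[0,1),\ f_0(z)=0}\frac{f_0''(z)}{|f_0'(z)|^3}\ne0 .
\]

Let $f_\theta=(e_0\cos\theta+e_0^\perp\sin\theta)\cdot V$, and let $F_\theta(c)$ be the corresponding integral \eqref{disp}. Take a cutoff $\phi$ equal to $1$ near the zeros of $f_0$, and supported where $f_0'\ne0$. For small $\theta$, an integration by parts gives
\[
F_\theta(c)=\frac1c\Big(\frac1{f_\theta'(1)}-\frac1{f_\theta'(0)}\Big)+\int_\R\frac{\varrho_\theta(\zeta)}{\zeta-c}\,d\zeta+\int_0^1\frac{1-\phi}{(f_\theta-c)^2}\,dz,
\]
where $\varrho_\theta$ is the image of the measure $(\phi/f_\theta')'dz$ under $f_\theta$. The bracket equals $a\theta+O(\theta^2)$, with $a$ real and nonzero.

The function $\varrho_\theta$ is compactly supported, and uniformly Lipschitz on each side of $0$. The two walls contribute to opposite sides of $0$. Since $f_\theta''(0)=f_\theta''(1)$, the jump of $\varrho_\theta$ at $0$ is $O(\theta)$. Moreover $\varrho_\theta\to\varrho_0$ uniformly, and $\varrho_0(0)=\varrho_*$. By the Plemelj formula, as $\theta\to0^\pm$,
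\[
F_\theta(|\theta|c)\longrightarrow\pm\frac ac+b,\qquad \im b=\pi\varrho_*\ne0,
\]
locally uniformly for $\im c>0$. For one of the two signs, the limit has a zero in the upper half-plane. By Hurwitz's theorem, $V$ is unstable.

\medskip\noindent{\bf The instability survives viscosity.} Let $V$ be unstable. We may take $e$ of rational slope, and consider the frequencies $\xi=ke\in\Z^2$, $k\to\infty$. Set $\lambda=-ikc$ and normalize the pressure. The component $q=e\cdot\hat y$ must then solve
\[
\Big(f-c+\frac ik\pa_z^2\Big)q-f'\int_0^zq=1,\qquad q(0)=q(1)=0,\qquad\int_0^1q\,dz=0 .
\]
For $\im c>0$, let $T_k$ be the inverse of $f-c+ik^{-1}\pa_z^2$ with Dirichlet conditions. It is bounded on $L^2$ by $1/\im c$, and converges strongly to $T_\infty=(f-c)^{-1}$. The operator $J:q\mapsto f'\int_0^zq$ is compact, so $T_kJ\to T_\infty J$ in norm. The limit is a Volterra operator.

For large $k$, the equation with its Dirichlet conditions therefore has a solution $q_k(c)$, holomorphic in $c$ on any given relatively compact open subset of the upper half-plane. Solving the limit equation explicitly, we find
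\[
\int_0^1q_k(c)\,dz\longrightarrow-c\int_0^1\frac{dz}{(f-c)^2}
\]
locally uniformly. Hurwitz's theorem provides zeros $c_k$ of the left-hand side that converge to a root of \eqref{disp} with $\im c>0$. The component $e^\perp\cdot\hat y$ is then obtained by one more application of $T_k$. As $\re\lambda=k\im c_k$, the proof is complete.\qed

\end{document}
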